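# Generalized KPZ limit of dynamic exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exclusion processes on a ring of $N$ sites whose rates depend on the nearby slopes and, as in the dynamic ASEP, on the value of the height function. The asymmetry has order $N^{-1/2}$. We prove that the height function, started from deterministic data, converges to the solution of the quasilinear generalized KPZ equation. The hypotheses are a gradient condition on the leading part of the asymmetry and the vanishing of the divergent terms in the mean velocity. The limiting coefficients are explicit, and every such equation with smooth bounded coefficients and uniformly positive diffusivity occurs. The proof needs neither duality nor an invariant measure.

## 1. Introduction

A *dynamic exclusion process* is a random interface whose jump rates depend on its current height. Fix an even integer $N$ and put $\lambda=N^{-1/2}$. The state is a height function $s:\mathbb Z_N\to\mathbb Z$ with slopes $\eta_x=s(x)-s(x-1)\in\{\pm1\}$. The variable $\zeta_x=(\eta_{x+1}-\eta_x)/2$ equals $1$ at a local minimum, $-1$ at a local maximum and $0$ elsewhere. The flip $s(x)\mapsto s(x)+2\zeta_x$, which exchanges $\eta_x$ and $\eta_{x+1}$, occurs at rate
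$$
c_x=A_\lambda(H_t(x-1),\tau_x\eta)+\lambda\zeta_xB_\lambda(H_t(x-1),\tau_x\eta),\qquad H_t(x)=\lambda s_t(x)-\lambda^2(V+\lambda V_1)t. \tag{1.1}
$$
Here $(\tau_x\eta)_y=\eta_{x+y}$, the functions $A_\lambda,B_\lambda$ are local in $\eta$, and the constants $V,V_1$ fix a moving frame. The basic example is Borodin's dynamic ASEP [Bor20]. With asymmetry $q=e^{-\epsilon}$ and dynamic parameter $1$, a corner whose neighbours have height $j$ flips at rate $\frac{1+q}2-\zeta_x\frac{1-q}2\tanh(\epsilon j/2)$.

In this paper we find the weakly asymmetric scaling limit of a large class of these processes. It is the *quasilinear generalized KPZ equation*
$$
\partial_th=a(h)\partial_x^2h+f(h)(\partial_xh)^2+k(h)\partial_xh+g(h)+\sqrt{2a(h)}\,\xi, \tag{1.2}
$$
where $\xi$ is space-time white noise on the circle $\mathbb T=\mathbb R/\mathbb Z$. The height dependence thus survives in the diffusivity, the nonlinearity and the noise.

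We first recall the related work. The dynamic ASEP has a Markov duality and an explicit stationary measure [BC20]. Corwin, Ghosal and Matetski [CGM20] proved that under very weak asymmetry, $\epsilon=N^{-1}$, it converges to a linear equation, the space-time Ornstein–Uhlenbeck process. They asked which equation governs the regime $\epsilon=N^{-1/2}$, and whether a modification of the model has a KPZ-type limit. That question is our starting point. A deterministic dynamic KPZ equation appears in the hydrodynamic study [RW26] of a related model.

For rates that depend only on slopes, the usual KPZ equation was derived from ASEP in [BG97] and from certain non-simple exclusion processes in [DT16]. Gradient models in equilibrium are treated in [GJ14, GP18]. For non-stationary data, Yang treated ASEP with a local perturbation of order $N^{-1}$, first of gradient type [Yan23] and then arbitrary [Yan24]. A proof for weakly asymmetric simple exclusion by regularity structures is in [HMW25].

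Equation (1.2) is a central example in the theory of singular stochastic PDEs; see [BGHZ22] for constant $a$ and [GH19, BGN24] for the quasilinear case. Heat equations with nonlinear noise arise as density limits of long-range voter and contact processes [MT95]. To our knowledge, (1.2) with non-constant $a$ or $f$ has not been derived before from a growth model with finite-range interactions.

### 1.1. Main results

Let $E_m$ denote expectation for independent slopes of mean $m$, and write $\bar X(h,m)=E_mX(h,\cdot)$.

**Assumption 1.1.**

(i) For some $r\ge3$, the functions $A_\lambda$ and $B_\lambda$ involve only the slopes $\eta_y$ with $|y|\le r$ and $y\neq0,1$. They are smooth in $(\lambda,h)\in[0,1]\times\mathbb R$ and bounded together with all derivatives. In the expansions
$$A_\lambda=a+\lambda a_1+O(\lambda^2),\qquad B_\lambda=b_0+\lambda b_1+\lambda^2b_2+O(\lambda^3),$$
the function $a$ depends only on $h$, and $a\ge a_->0$.

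(ii) There is a local function $\mathsf q(h,\eta)$ with $2\zeta_0b_0(h,\eta)=\mathsf q(h,\tau_1\eta)-\mathsf q(h,\eta)$.

(iii) For all $h$, we have $\bar b_0(h,0)=V$, $\partial_m\bar b_0(h,0)=0$ and $\bar b_1(h,0)=V_1$.

Condition (ii) is the gradient condition, imposed only at leading order and at frozen height. It does not make Bernoulli measures invariant for (1.1).

To explain (iii), note that the formal macroscopic velocity is $N\{(1-m^2)\bar B_\lambda(h,m)-V-\lambda V_1\}$ at $m=\lambda\partial_xh$. Condition (iii) says exactly that its terms of order $N$ and $N^{1/2}$ vanish. The remaining terms suggest
$$
f(h)=\tfrac12\partial_m^2\bar b_0(h,0)-V,\qquad k(h)=\partial_m\bar b_1(h,0). \tag{1.3}
$$
They also suggest $g=\bar b_2(h,0)$, which is wrong in general. The correct drift is given in (2.3) and contains a Green–Kubo term.

We interpret (1.2) through a nonlinear Hopf–Cole transform. Define $\Psi,\Phi,K$, all vanishing at $0$, and $G$ by
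$$
\Psi'(h)=\exp\int_0^h\frac fa,\qquad \Phi'=\frac{\Psi'}a,\qquad K'=k\Phi',\qquad G=g\Phi'.
$$
Then $\Psi''=f\Phi'$, so multiplying (1.2) by $\Phi'(h)$ formally removes the quadratic term.

**Definition 1.2.** A solution of (1.2) is a continuous adapted random field $h$ that satisfies, weakly in space and in the Itô sense,
$$
\partial_t\Phi(h)=\partial_x^2\Psi(h)+\partial_xK(h)+G(h)+\sqrt{2a(h)}\,\Phi'(h)\,\xi. \tag{1.4}
$$

For constant coefficients this is the Hopf–Cole solution. A reduction to an Itô equation of this kind is used for renormalized solutions in [BGN24].

**Theorem 1.3.** *Under Assumption 1.1, let $h^N_t(x)=H_{N^2t}(Nx)$, interpolated linearly in $x\in\mathbb T$. Suppose that the initial data $h_0^N$ are deterministic, converge uniformly to $h_0$, and are bounded in $C^\alpha(\mathbb T)$ for every $\alpha<\frac12$. Let $f,k,g$ be given by (1.3) and (2.3). Then (1.2) has a pathwise unique global solution $h$ started from $h_0$, and $h^N\Rightarrow h$ in $D([0,\infty),C(\mathbb T))$.*

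The theorem covers the models of [Yan23, Yan24] and the periodic version of [BG97]. It also produces every equation of the form (1.2).

**Corollary 1.4.** *Let $a,f,k,g$ be bounded together with all derivatives, with $\inf a>0$. Put $\pi=\frac13(\eta_{-2}\eta_{-1}+\eta_{-1}\eta_2+\eta_2\eta_3)$. There is a function $b_2(h)$ such that the process with $V=V_1=0$ and*
$$A_\lambda=a(h),\qquad B_\lambda=f(h)\pi+\tfrac12\lambda k(h)(\eta_{-1}+\eta_2)+\lambda^2b_2(h) \tag{1.5}$$
*converges to (1.2).*

For the dynamic ASEP with $q=e^{-\lambda}$, the leading velocity is $-\frac12\tanh(h/2)+\frac12\tanh(h/2)m^2$. The first term is a divergent restoring force. It violates (iii), so that model itself is not covered. Taking $a=1$, $f=\frac12\tanh(h/2)$ and $k=g=0$ in Corollary 1.4 removes this force and keeps the nonlinearity. Then $2\sinh(h^N/2)$, the transform used in [CGM20], converges to the solution of
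$$\partial_tZ=\partial_x^2Z+\sqrt{2+Z^2/2}\;\xi .$$
A nearest-neighbour example is given by the rates $a(H(x-1))+\lambda V\zeta_x$. Its limit is (1.2) with $f=-V$, $k=0$ and $G=\Psi''''/12$.

The proof starts from a microscopic version of (1.4). Its error is $N$ times a local function whose Bernoulli mean is $O(m^3)$ at leading order. The height dependence moves local statistics away from Bernoulli by $O(1/N)$, so this error contributes at order one. We compute the contribution by constructing an approximately invariant measure. The estimates hold as long as the interface satisfies a Hölder bound, and a deterministic regularity estimate shows that this bound persists.

Several ideas come from earlier work. Correcting a reference measure by a local potential goes back to non-gradient hydrodynamics [FUY96]. The dyadic block replacement is from [GJ14, GJS17], and the use of a priori regularity in a Boltzmann–Gibbs principle is from [Yan23]. Appendix A follows the approach of Otto and Weber [OW15, OW17].

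### 1.2. Further directions

We expect Theorem 1.3 to hold without the gradient condition, with further counterterms. Our argument does not prove this: the correction to the reference measure would have strength $\lambda$ instead of $\lambda^2$ and a much longer range. We also do not treat the full line, since our Feynman–Kac estimate is global in space.

### 1.3. Notation

Let $s^x$ be $s$ flipped at $x$, and $D_xF(s)=F(s^x)-F(s)$. The generator is $\mathcal L=\sum_xc_xD_x$. We write $\nabla$ for the forward difference, $\Delta$ for the discrete Laplacian, and $|\varphi|_p$ for the $\ell^p(\mathbb Z_N)$ norm. We fix $T>0$ and take $N$ large. Constants $C$ depend only on the rates and $T$.

A *polynomial* is a finite sum $X=\sum_IX_I(h)\eta_I$, where $\eta_I=\prod_{y\in I}\eta_y$. Its norm is $|X|=\sum_I\|X_I\|_{C^3}$, and its support is the union of the sets $I$ that occur. All our polynomials have degree at most $4r+2$. We write $\bar X=\sum_j\bar X_j(h)m^j$ and call $X$ *balanced* if $\bar X=0$. Its value at site $x$ is
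$$X[x]=X(H_t(x),\tau_x\eta).$$

On polynomials, $D_y$ and $\tau=\tau_1$ act at fixed $h$. A *gradient* is a polynomial $(\tau-1)X$. The generator of symmetric exclusion is $S=\sum_yD_y$. At fixed $h$, set
$$\langle\!\langle X,X'\rangle\!\rangle=\sum_x\operatorname{Cov}_{E_0}(X,\tau_xX').$$
This form vanishes on gradients, and the non-constant monomials modulo translation are orthonormal. On the resulting Hilbert space, $S$ is bounded, self-adjoint and non-positive.

### Outline

Section 2 derives the microscopic equation and deduces the main results from the later sections. Section 3 proves the Boltzmann–Gibbs principle. Section 4 proves tightness, and Section 5 identifies the limit. Appendix A contains the deterministic estimate. Appendix B proves uniqueness and non-explosion for (1.2).

## 2. Microscopic equation and proof of Theorem 1.3

Normalize $\mathsf q$ by $E_0\mathsf q=0$. It is then linear in $b_0$ and supported in $[-r,r-1]$. Put $\Sigma=\eta_{-r}+\dots+\eta_{-1}$.

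**Lemma 2.1.** *We have $\partial_h\bar{\mathsf q}=O(m^3)$ and*
$$E_m[\Sigma b_0]=(rV+f+V)m+O(m^2),\qquad E_0[\Sigma^2b_0]=rV+\tfrac23(f+V).$$

*Proof.* Apply the linear functional $\eta_I\mapsto m^{|I|-1}\sum_{x\in I}x$ to Assumption 1.1(ii). This gives $\partial_m\bar{\mathsf q}=\bar b_0=V+(f+V)m^2+O(m^3)$, which proves the first claim.

Let $\beta_{j,i}$ be the total coefficient in $b_0$ of the monomials of degree $j$ with exactly $i$ negative sites. For $1\le i\le j$, consider the functional sending a monomial of degree $j+1$ to the distance between its $i$-th and $(i+1)$-th sites. It vanishes on gradients, and its value on $2\zeta_0b_0$ is $\beta_{j,i}-\beta_{j,i-1}$. Hence $\beta_{1,i}=0$ and $\beta_{2,i}=(f+V)/3$ for all $i$. The two expectations equal $\beta_{1,1}+(rV+\beta_{2,1}+2\beta_{2,2})m+O(m^2)$ and $rV+2\beta_{2,2}$. ∎

Define
$$
\begin{aligned}
\mathcal W&=\tau_{r+1}\big(2\zeta_0a_1+2\zeta_0^2b_0-V-f\eta_0\eta_1\big),\\
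\mathcal V&=\tau_{r+1}\big(\eta_{-r}\,\tau\partial_h\mathsf q-2\zeta_0(b_1+\Sigma\,\partial_hb_0)\big).
\end{aligned}\tag{2.1}
$$
Both are supported in $[1,2r+1]$, with $\bar{\mathcal W}=O(m^3)$ and $\bar{\mathcal V}=O(m^4)$. The first will be the error in the Hopf–Cole transform. The second measures the failure of invariance of the uniform measure. Lemma 3.3 shows that
$$
\mathcal B(h)=\lim_{\mu\downarrow0}\langle\!\langle\mathcal W,(\mu-S)^{-1}\mathcal V\rangle\!\rangle \tag{2.2}
$$
exists. The drift in Theorem 1.3 is $g=G/\Phi'$, where
$$
G=G_0+\frac{\Phi'}a\mathcal B,\qquad G_0=\Phi'E_0[b_2]+\Big(\Phi'\big(E_0[\Sigma b_1]-\tfrac12k\big)\Big)'+\frac{\Psi''''}{12}. \tag{2.3}
$$
The limit (2.2) is a bilinear form on finite-dimensional spaces, and $\Phi''/\Phi'=(f-a')/a$. Thus $g$ is bounded together with all derivatives, and $g(h)$ depends only on the rates near height $h$.

We call the model *localized* if $f$ and $k$ have compact support. In that case $\Phi'$ and $\Psi'$ are bounded away from zero, and $\Phi',\Psi',K,G$ are bounded with all derivatives. **In the next proposition and in Sections 3–5, the model is localized.**

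**Proposition 2.2.** *With $x'=x-r-1$,*
$$
d\Phi(H(x))=\big\{\Delta\Psi(H)(x)+\lambda^2\nabla K(H)(x')+\lambda^4G(H(x'))+\lambda^2\mathcal E_{x'}\big\}dt+dM(x). \tag{2.4}
$$
*The martingales $M(x)$ have no common jumps, their jumps are $O(\lambda)$, and*
$$
\tfrac d{dt}\langle M(x)\rangle=2\lambda^2(a\Phi'^2)(H(x))\,(1-\eta_x\eta_{x+1})+O(\lambda^3). \tag{2.5}
$$
*The error is*
$$
\mathcal E_x=\big(\Phi'\mathcal W-\lambda^2\Phi'a^{-1}\mathcal B+\lambda W_1+\lambda^2W_2\big)[x]+O(\lambda^3), \tag{2.6}
$$
*where $W_1,W_2$ are fixed polynomials supported in $[1,2r+1]$, with $E_mW_1=O(m^2)$ and $E_0W_2=0$.*

*Proof.* Let $\Phi'_\lambda(h)=(\Phi(h+\lambda)-\Phi(h-\lambda))/(2\lambda)$. A flip at $x$ changes $\Phi(H(x))$ by $2\lambda\zeta_x\Phi'_\lambda(H(x-1))$. Since $2\zeta_x^2=1-\eta_x\eta_{x+1}$, this gives (2.5).

Take $x=0$ and $h=H(-r-1)$, so that $H(-1)=h+\lambda\Sigma$. The drift of $\Phi(H(0))$ is $\Delta\Psi(H)(0)+\lambda^2W$, where
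$$
W=\frac2\lambda\zeta_0(\Phi'_\lambda A_\lambda)(H(-1))+2\zeta_0^2(\Phi'_\lambda B_\lambda)(H(-1))-(V+\lambda V_1)\Phi'(H(0))-\frac{\Delta\Psi(H)(0)}{\lambda^2}.
$$
Taylor's formula gives
$$\Delta\Psi(H)(0)=2\lambda\zeta_0\Psi'(H(-1))+\lambda^2\Psi''(h)\eta_0\eta_1+O(\lambda^3).$$
Since $\Psi'=a\Phi'$ and $\Psi''=f\Phi'$, the function $W$ is smooth at $\lambda=0$, where it equals $\Phi'\tau_{-r-1}\mathcal W$.

We expand $E_mW$ to total degree two in $(\lambda,m)$. The first term of $W$ has mean zero. By Lemma 2.1, the second contributes
$$
\begin{aligned}
&(V+\lambda V_1+fm^2)\Phi'+\lambda m\big\{k\Phi'+(r+1)V\Phi''+\Psi'''\big\}\\
&\quad+\lambda^2\big\{\Phi'E_0[b_2]+(\Phi'E_0[\Sigma b_1])'+\tfrac{r+1}2V\Phi'''+\tfrac13\Psi''''\big\}.
\end{aligned}
$$
The third and fourth contribute
$$
-(V+\lambda V_1)\Phi'-(r+1)V\big(\lambda m\Phi''+\tfrac12\lambda^2\Phi'''\big)-\big(m\partial_h+\tfrac\lambda2\partial_h^2\big)^2\Psi .
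$$
The mean of $K(h+\lambda\eta_{-r})-K(h)$ is $\lambda mk\Phi'+\frac12\lambda^2(k\Phi')'$ to this order. After subtracting it, only $\lambda^2G_0$ remains. Expanding $W-K(h+\lambda\eta_{-r})+K(h)-\lambda^2G_0$ in $\lambda$ therefore gives (2.6). ∎

*Proof of Theorem 1.3 and Corollary 1.4.* For a localized model, $h^N$ is tight by Proposition 4.1, and its limit points solve (1.2) by Proposition 5.1. Lemma B.1 gives pathwise uniqueness. The Yamada–Watanabe theorem then gives a strong solution and uniqueness in law. This proves the theorem for localized models.

The six monomials in $2\zeta_0\pi$ cancel in pairs modulo translation, and $\bar\pi=m^2$. So (1.5) satisfies Assumption 1.1 and has the prescribed $a,f,k$. By (2.3), adding a function of $h$ to $b_2$ adds the same function to $g$. Thus every $g$ can be obtained, and the corollary follows from the theorem. In particular, (1.2) has a strong solution from $h_0$, and from any constant, whenever $f$ and $k$ have compact support. Lemma B.2 extends this to general $f,k$.

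For a general model, choose $\vartheta\in C_c^\infty(\mathbb R)$ equal to $1$ near $[-L,L]$. Replace $B_\lambda$ by
$$B_\lambda-(1-\vartheta)\big(f\pi+\lambda(b_1-V_1)\big).$$
The new model satisfies Assumption 1.1, with coefficients $\vartheta f$ and $\vartheta k$, so it is localized. The two particle systems can be coupled to agree until the height leaves $[-L,L]$. By Lemma B.1, the solutions of the two equations also agree until they leave $[-L,L]$. Since $h$ is global, letting $L\to\infty$ finishes the proof. ∎

## 3. Boltzmann–Gibbs principle for the dynamic process

Put $\delta=10^{-4}$ and $\gamma=\delta/4$. For a small $\kappa>0$, define
$$
\mathcal G=\big\{s:\ |s(0)|\le N^3,\ \ |s(x)-s(y)|\le N^\kappa|x-y|^{1/2}\text{ for all }x,y\big\},
$$
and let $\sigma$ be the exit time from $\mathcal G$. In this section $\lesssim$ hides a factor $CN^{C\kappa}$, and in particular logarithms. The exponent $C$ depends only on $r$. We take $\kappa$ so small that all such factors below are at most $N^{\gamma/8}$.

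The main result of this section is the following.

**Proposition 3.1.** *There are events $\mathcal A_N$ with $\mathbb P(\mathcal A_N)\to1$ such that the following holds. Let $X_x$ be either $\mathcal E_x$ or $\lambda^2(a\Phi'^2)(H(x))\eta_x\eta_{x+1}$. Let $\varphi_t(x)$ be deterministic with $|\varphi_t|_1\le2$, and put $\|\varphi\|^2=\int_0^{N^2T}|\varphi_t|_2^2dt$. Then*
$$
\mathbb P\Big(\mathcal A_N,\ \sup_{t\le N^2T}\Big|\int_0^{t\wedge\sigma}\sum_x\varphi_{t'}(x)X_x\,dt'\Big|>N^{1/2-\gamma/4}\|\varphi\|+CN^{1/4}\Big)\le e^{-\sqrt N}.
$$

### 3.1. Decomposition of local functions

A function is *odd at $y$* if it changes sign under the flip at $y$. The *elementary* polynomials $(\eta_{y+1}-\eta_y)\eta_I$, with $y,y+1\notin I$, are odd at $y$. The symbol $J_y$ always denotes a polynomial odd at $y$. Since only the flip at $x$ changes $H(x)$, the function $J_y[x]$ is odd at $x+y$ when $y\ne0$. We use two decompositions.

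**(D1)** A balanced polynomial $X$ supported in an interval of length $\ell$ is a combination of elementary polynomials in that interval, of total norm at most $C\ell|X|$. Indeed, each monomial can be moved to a fixed monomial of the same degree in $C\ell$ nearest-neighbour steps.

**(D2)** For $\ell$ a power of two, let $m_\ell$ be the average of $\eta$ over $(\ell,2\ell]$, and put $Q_{j,\ell}=m_\ell m_{2\ell}\cdots m_{2^{j-1}\ell}$. Telescoping writes $Q_{j,\ell}-Q_{j,2\ell}$ as a sum of $j$ terms
$$
(m_{\ell'}-m_{2\ell'})P=\sum_{\ell'<y<4\ell'}\theta_y\zeta_yP,\qquad \ell\le\ell'<2^j\ell,\quad|\theta_y|\le2. \tag{3.1}
$$
Here $P$ is a product of $j-1$ averages over disjoint blocks outside $(\ell',4\ell']$. So each summand is odd at $y$. On $\mathcal G$ we have $|P[x]|\lesssim\ell^{-(j-1)/2}$ and $|Q_{j,\ell}[x]|\lesssim\ell^{-j/2}$. The same bounds hold in $L^2(E_0)$ with a constant in place of the hidden factor.

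**Lemma 3.2.** *Let $R$ be a large power of two. Then*
$$
\mathcal V=-S\chi_R+(\tau-1)\Upsilon+\mathcal R,\qquad\mathcal R=\sum_yJ_y+\sum_{j\ge4}\bar{\mathcal V}_jQ_{j,R}. \tag{3.2}
$$
*Here $\chi_R$ is balanced and supported in $[R,R^9]$. The polynomials $\Upsilon$ and $J_y$ are supported in $[1,R^9]$, and $E_0\Upsilon=0$. Moreover,*
$$|\chi_R|+|\Upsilon|\le CR^9,\qquad\sum_y|J_y|\le CR^{-1/2}.$$

*Proof.* By expanding in a basis, we may assume that $\mathcal V$ does not depend on $h$. The polynomial $X=\mathcal V-\sum_j\bar{\mathcal V}_jQ_{j,R}$ is balanced and supported in $[1,CR]$. By (D1), it is a combination of elementary polynomials of total norm at most $CR$. Translate each so that its bond is $y_0=2R^8$, and write $e_I=(\eta_{y_0+1}-\eta_{y_0})\eta_I$. This changes $X$ by a gradient $(\tau-1)\Upsilon$ with $|\Upsilon|\le CR^9$.

If $|I|=|I'|=j-1$, exchanging sites one at a time writes $e_I-e_{I'}$ as a signed sum of at most $j-1$ *double differences*
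$$
(\eta_{x_2}-\eta_{x_1})(\eta_{x_4}-\eta_{x_3})\,\eta_{x_5}\cdots\eta_{x_{j+2}}, \tag{3.3}
$$
with distinct sites, $x_1<x_2$ and $x_3<x_4$. On the other hand, shifting a monomial of degree $j$ one site at a time shows that some sum $e_{I_1}+\dots+e_{I_j}$ is a gradient. So $e_I$ equals $j^{-1}\sum_i(e_I-e_{I_i})$ up to a gradient. Hence $X=X'+(\tau-1)\Upsilon$, where $X'$ is a combination of double differences of total norm at most $CR$. Their lengths satisfy $L_1:=x_2-x_1=1$ and $L_2:=x_4-x_3\le CR$.

Put $p=1/(8r+12)$, $\mathsf P=1+pS$ and $n=R^8$, and set $\chi_R=p\sum_{i<n}\mathsf P^iX'$. Then $X'=-S\chi_R+\mathsf P^nX'$. The operator $\mathsf P$ preserves balance, does not increase the norm, and extends supports by at most one site on each side. This gives the claims about $\chi_R$.

On the terms (3.3), $\mathsf P$ acts as a lazy stirring chain for the labelled sites. When $L_1=1$ or $L_2=1$, the swap within that pair is replaced by killing with probability $2p$. Set $L_1=L_2=0$ after killing. Until then, $L_1$ is a lazy symmetric walk absorbed at zero. So at time $n$ we have $\mathbb EL_1\le1$, and the survival probability is at most $Cn^{-1/2}$.

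Let
$$O=-\tfrac12\sum_{i\in\{1,2\},\,i'\in\{3,4\}}(-1)^{i+i'}|x_i-x_{i'}|.$$
This is the length of $[x_1,x_2]\cap[x_3,x_4]$. The stirring generator maps $x_ix_{i'}$ to $-\mathbf 1\{|x_i-x_{i'}|=1\}$, and maps $|x_i-x_{i'}|$ to $2\cdot\mathbf 1\{|x_i-x_{i'}|=1\}$. Therefore $(x_2-x_1)(x_4-x_3)-O$ is harmonic for stirring. It is antisymmetric in each pair, so it is also a martingale for the killed chain. Since $0\le O\le L_1$, we get $\mathbb E[L_1L_2]\le CR$ at time $n$. By Cauchy–Schwarz,
$$\mathbb E\min(L_1,L_2)\le C(Rn^{-1/2})^{1/2}=CR^{-3/2}.$$
Moving sites across the shorter interval writes (3.3) as a combination of elementary polynomials of total norm at most $C\min(L_1,L_2)$. Thus $\mathsf P^nX'=\sum_yJ_y$ with $\sum_y|J_y|\le CR^{-1/2}$. ∎

**Lemma 3.3.** *The limit (2.2) exists, and $\langle\!\langle\mathcal W,\chi_R\rangle\!\rangle=\mathcal B+O(R^{-1/2}\log R)$ uniformly in $h$.*

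*Proof.* Put $\Gamma_Z=\sum_x\tau_xZ$ and
$$\|Z\|_0^2=\langle\!\langle Z,Z\rangle\!\rangle,\qquad\|Z\|_1^2=\langle\!\langle Z,-SZ\rangle\!\rangle=\tfrac12E_0(D_0\Gamma_Z)^2.$$
Oddness gives
$$
\langle\!\langle J_y,Z\rangle\!\rangle=-\tfrac12E_0[J_yD_y\Gamma_Z],\qquad|\langle\!\langle J_y,Z\rangle\!\rangle|\le\|J_y\|_{L^2(E_0)}\|Z\|_1. \tag{3.4}
$$
Also $\|Q_{j,\ell}\|_0\le C\ell^{-1}$ for $j\ge3$. Together with (D1) and (D2), this yields, for $\ell\ge2$,
$$
|\langle\!\langle\mathcal W,Z\rangle\!\rangle|\le C\big(\|Z\|_1\log\ell+\ell^{-1}\|Z\|_0\big),\qquad|\langle\!\langle\mathcal R,Z\rangle\!\rangle|\le CR^{-1/2}\|Z\|_1.
$$
Take $Z=(\mu-S)^{-1}\mathcal W$ and $\ell\asymp\mu^{-1/2}$. Since $\mu\|Z\|_0^2+\|Z\|_1^2=\langle\!\langle\mathcal W,Z\rangle\!\rangle$, we get $\sqrt\mu\|Z\|_0+\|Z\|_1\le C\log(1/\mu)$. By (3.2),
$$
\langle\!\langle Z,\mathcal V\rangle\!\rangle-\langle\!\langle\mathcal W,\chi_R\rangle\!\rangle=-\mu\langle\!\langle Z,\chi_R\rangle\!\rangle+\langle\!\langle Z,\mathcal R\rangle\!\rangle .
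$$
This is $O(R^{-1/2}\log R)$ for $\mu\in[R^{-40},R^{-20}]$. These intervals overlap for consecutive powers of two, and the errors are summable. Both claims follow. ∎

### 3.2. An approximately invariant measure

Let $R$ now be the power of two in $[N^\delta,2N^\delta)$. Define
$$
\chi=a^{-1}\chi_R,\qquad U=\lambda^2\sum_x\chi[x],\qquad\nu(F)=\sum_sF(s)e^{U(s)},\qquad\mathcal D(F)=\sum_y\nu\big((D_yF)^2\big).
$$
These depend on time through $H$, and all estimates below are uniform in time. The polynomial $\omega=D_0\Gamma_\chi$ is supported in $[-2R^9,2R^9]$, and $|\omega|\le CR^9$. We have $|U|\le CR^9$, $|D_yU|\le C\lambda^2R^9$, and
$$
D_yU=\lambda^2\omega(H(z),\tau_y\eta)+O(\lambda^3R^{40})\qquad\text{if }|z-y|\le R^{30}. \tag{3.5}
$$
Moreover $\zeta_0\omega$ is balanced. Indeed, $E_m[\zeta_0\omega]=-2\sum_yE_m[\zeta_y\chi]$, and the sum telescopes to zero.

A family $(X_x)$ of functions of $s$ has *size $\alpha$* if
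$$
\Big|\sum_x\varphi(x)\,\nu(F^2X_x)\Big|\lesssim\alpha|\varphi|_2\,\mathcal D(F)^{1/2}+\lambda^2R^{-1/2}|\varphi|_1 \tag{3.6}
$$
for every $\varphi$ and every $F$ supported in $\mathcal G$ with $\nu(F^2)=1$. It is *negligible* if it has size $R^{-1/2}$. We write $X\approx X'$ when the difference is negligible. Any family with $|X_x|\lesssim\lambda^2R^{-1/2}$ on $\mathcal G$ is negligible.

A *current of strength $\alpha$* is a family $\sum_yJ_{x,y}$ in which $J_{x,y}$ is odd at $y$ and $|J_{x,y}|\le\alpha_{y-x}$ on $\mathcal G$, with $\sum_z\alpha_z\lesssim\alpha$.

**Lemma 3.4.**

(a) *For a current of strength $\alpha\le1$, the family $\sum_yJ_{x,y}(1+\frac12D_yU)$ has size $\alpha$. In particular, currents of strength $R^{-10}$ are negligible.*

(b) *If $X$ is supported in $[1,R^{40}]$, $|X|\le R^{40}$ and $\bar X=O(m^2)$, then $\lambda X[x]\approx0$.*

(c) *If $X$ is supported in $[-R^{40},R^{40}]$ and $|X|\le R^{40}$, then $\lambda^2X[x]\approx\lambda^2\bar X(H(x),0)$.*

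(d) *The family $(X-\lambda^2\langle\!\langle X,\chi\rangle\!\rangle)[x]$ has size $1$ for $X=\Phi'\mathcal W$, and is negligible for $X=\mathcal R$.*

*Proof.* (a) If $J$ is odd at $y$, then so is $J(1+e^{D_yU})e^U$. Hence
$$
\nu\big(F^2J(1+e^{D_yU})\big)=-\tfrac12\nu\big(D_y(F^2)\,J(1+e^{D_yU})\big).
$$
Only states with $s\in\mathcal G$ or $s^y\in\mathcal G$ contribute, and $|J(s)|=|J(s^y)|$. So the right side is at most $C\sup_{\mathcal G}|J|\,\nu((D_yF)^2)^{1/2}$ in absolute value. Sum using Young's convolution inequality. Replacing $e^{D_yU}$ by $1+D_yU$ costs $\lesssim\lambda^4R^{18}$ on $\mathcal G$.

(b), (c) Suppose $X$ is supported in $[1,3R^{40}]$ and $\bar X=O(m^i)$, where $i\in\{1,2\}$. Apply (D1) to $X-\sum_j\bar X_jQ_{j,1}$, and then (D2) up to a scale $\ell\asymp N^{3/4}$. This writes $X[x]$ as a current of strength $R^{80}\ell^{(3-i)/2}$, plus a term that is $\lesssim R^{40}\ell^{-i/2}$ on $\mathcal G$. After multiplication by $\lambda^{3-i}$, both are negligible. This proves (b). For (c), subtract the mean and first replace $H(x)$ by $H(x-2R^{40})$, at a cost $O(\lambda^3R^{80})$.

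(d) Let $\alpha=1$ or $\alpha=R^{-1/2}$ in the two cases, and put $\ell_1=R^{20}$. By (D1), (D2) and Lemma 3.2,
$$X=\sum_{y\geq1}J_y+\sum_{j\ge3}\bar X_jQ_{j,\ell_1}.$$
These $J_y$ are supported in $[1,CR^{20}]$, have total norm at most $CR^{20}$, and form a current of strength $\alpha$. For $X=\mathcal R$, the last point uses that only $j\ge4$ and scales at least $R$ occur.

Put $Z=-\frac12\sum_yJ_y\,\tau_y\omega$. By (a) and (3.5), the family $(\sum_yJ_y-\lambda^2Z)[x]$ has size $\alpha$. By (c), we may replace $Z$ by $E_0Z$. By (3.4), $E_0Z=\sum_y\langle\!\langle J_y,\chi\rangle\!\rangle$. This equals $\langle\!\langle X,\chi\rangle\!\rangle$, because every monomial of $Q_{j,\ell_1}$ has diameter larger than $R^9$.

It remains to show that $(\bar X_jQ_{j,\ell_1})[x]$ has size $\alpha$. Telescope up to scale $\asymp N^{3/4}$. The remainder is $\lesssim N^{-9/8}$ on $\mathcal G$, and the terms (3.1) form a current of strength $\alpha$. By (a), we only need to show that
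$$
(\bar X_jP)[x]\sum_{\ell'<y<4\ell'}\theta_y\,\zeta_{x+y}D_{x+y}U
$$
is negligible at each scale $\ell'\ge\ell_1$. Here $|P[x]|\lesssim1/\ell'$ on $\mathcal G$.

The values of $y$ within $3R^9$ of an endpoint contribute $\lesssim\lambda^2R^{18}/\ell'\le\lambda^2R^{-2}$. For the other values, use (3.5) with $z=x+y-3R^9$, and apply (D1) to the balanced polynomial $\zeta_0\omega$. The resulting flips leave $H(z)$ and $(\bar X_jP)[x]$ unchanged. So, up to a negligible error, these values give a current of strength $\lambda^2R^{18}$, which is negligible. ∎

Let $\mathcal L^*$ be the adjoint of $\mathcal L$ for counting measure, and put $\Pi=e^{-U}\mathcal L^*e^U-\partial_tU$. This function would vanish if $\nu$ solved the forward equation.

**Lemma 3.5.** *For $F$ supported in $\mathcal G$,*
$$\nu(F^2\Pi)\le\tfrac14a_-\mathcal D(F)+N^{-1-\gamma}\nu(F^2).$$

*Proof.* We show that $\lambda^{-2}\Pi$ is the sum over sites of a negligible family. The lemma then follows from (3.6) with $\varphi\equiv\lambda^2$, Young's inequality and $R^{-1/2}\le N^{-2\gamma}$. With $\tilde c_y(s)=c_y(s^y)$,
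$$
\Pi=\sum_yD_yc_y+\sum_y\tilde c_yD_yU+\frac12\sum_y\tilde c_y(D_yU)^2-\partial_tU+O(N\lambda^6R^{27}).
$$

*First term.* We have $D_yc_y=-2\lambda\zeta_yB_\lambda(H(y-1),\tau_y\eta)$. Put $y'=y-r-1$ and $\mathsf q_y=\mathsf q(H(y'),\tau_y\eta)$. The gradient condition gives
$$
D_yc_y=-\lambda(\mathsf q_{y+1}-\mathsf q_y)+\lambda^2v_y, \tag{3.7}
$$
where
$$
\begin{aligned}
\lambda v_y={}&\mathsf q(H(y'+1),\tau_{y+1}\eta)-\mathsf q(H(y'),\tau_{y+1}\eta)\\
&-2\zeta_y\big\{B_\lambda(H(y-1),\tau_y\eta)-b_0(H(y'),\tau_y\eta)\big\}.
\end{aligned}
$$
Expanding around $H(y')$ gives $v_y=\mathcal V[y']+O(\lambda)$. The remainder from the second line is odd at $y$, so it is a current of strength $\lambda$. The remainder from the first line is a translate of $\frac\lambda2\tau\partial_h^2\mathsf q+\frac{\lambda^2}6\eta_{-r}\tau\partial_h^3\mathsf q+O(\lambda^3)$. It is negligible by Lemmas 2.1 and 3.4(b),(c). Thus $v_y\approx\mathcal V[y']$.

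*Second term.* Fix $x$ and consider $\sum_y\tilde c_yD_y(\chi[x])$. By (D1), $\chi[x]$ is a sum of terms odd at sites in $[x+R,x+R^9]$, of total norm at most $CR^{18}$. These terms stay odd when multiplied by functions that those flips leave unchanged. In particular, the term $y=x$ is a current of strength $\lambda R^{18}$.

All other nonzero terms have $y\in\Lambda=[x+1,x+2R^9]$. With $a=a(H(x))$,
$$
\tilde c_yD_y(\chi[x])=aD_y(\chi[x])+D_y\big((c_y-a)\chi[x]\big)-\chi[x]\,D_yc_y .
$$
Sum over $y\in\Lambda$. The first part gives $(aS\chi)[x]$. The second is a current of strength $\lambda R^{27}$. In the third, insert (3.7). The two boundary terms are currents of strength $\lambda R^{18}$, since the ends of $\Lambda$ are far from the support of $\chi[x]$. In $\lambda^2\chi[x]\sum_{y\in\Lambda}v_y$, replace $v_y$ by $\mathcal V(H(x),\tau_{y'}\eta)$ at a cost $O(\lambda^3R^{27})$, and apply Lemma 3.4(c). We obtain
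$$
\sum_y\tilde c_yD_y(\chi[x])\approx\big(aS\chi-\lambda^2\langle\!\langle\mathcal V,\chi\rangle\!\rangle\big)[x].
$$

*Third and fourth terms.* By (3.5), Lemma 3.4(c) and $\frac12E_0\omega^2=\langle\!\langle\chi,-S\chi\rangle\!\rangle$,
$$
\tfrac12\lambda^{-2}\tilde c_y(D_yU)^2\approx-\lambda^2\langle\!\langle aS\chi,\chi\rangle\!\rangle[y].
$$
The summands of $\lambda^{-2}\partial_tU$ are $-\lambda^2(V+\lambda V_1)(\partial_h\chi)[x]$. They are negligible by Lemma 3.4(c).

*Conclusion.* By (3.2), $\mathcal V+aS\chi=(\tau-1)\Upsilon+\mathcal R$. So, up to negligible families,
$$
\lambda^{-2}\Pi=\sum_x\big((\tau-1)\Upsilon\big)[x]+\sum_x\big(\mathcal R-\lambda^2\langle\!\langle\mathcal R,\chi\rangle\!\rangle\big)[x].
$$
The second family is negligible by Lemma 3.4(d). Summation by parts turns the first sum into
$$
-\sum_x\Big\{\big(\lambda\eta_1\tau\partial_h\Upsilon+\tfrac12\lambda^2\tau\partial_h^2\Upsilon\big)[x]+O(\lambda^3R^9)\Big\}.
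$$
Since $E_0\Upsilon=0$ and $\tau\Upsilon$ does not involve $\eta_1$, Lemma 3.4(b),(c) applies. ∎

### 3.3. Proof of Proposition 3.1

Deterministic data have relative entropy of order $N$, which is too large for our purpose. A short initial time interval reduces it. Let $p_t$ be the law of the slopes at time $t$.

**Lemma 3.6.** *There is a deterministic $t_0\le N^{1/4}$ such that the event*
$$\mathcal A_N=\{s_{t_0}\notin\mathcal G\}\cup\{p_{t_0}(\eta(t_0))\le2^{-N}e^{N^{0.95}}\}$$
*has probability tending to one.*

*Proof.* Put $a_y=a(H_0(y))$. The rates are bounded, so $\mathbb E(c_y-a_y)^2\le C\lambda^2N^{1/2}$ for $t\le N^{1/4}$. Write $\mathcal I_t=\sum_{y,\eta}(D_y\sqrt{p_t})^2$. The inequality $\log z\le2(\sqrt z-1)$ and Cauchy–Schwarz give
$$
\frac d{dt}\sum_\eta p_t\log p_t\le2\sum_y\mathbb E\Big[c_y\frac{D_y\sqrt{p_t}}{\sqrt{p_t}}\Big]\le-\frac{a_-}2\mathcal I_t+C\sum_y\mathbb E(c_y-a_y)^2 .
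$$
Since $\sum p_t\log p_t\in[-N\log2,0]$, some $t_0\le N^{1/4}$ has $\mathcal I_{t_0}\le CN^{3/4}$.

Divide the ring into blocks of length $\asymp N^{1/12}$. Let $\hat p$ be the average of $p_{t_0}$ over configurations with the same block sums. Symmetric exclusion on an interval of length $\ell$ satisfies a logarithmic Sobolev inequality with constant $C\ell^2$, uniformly in the particle number [Yau97]. By tensorization,
$$\sum p_{t_0}\log(p_{t_0}/\hat p)\le CN^{1/6}\mathcal I_{t_0}\le CN^{11/12}.$$
The negative part of the logarithm has mean at most one. By Markov's inequality, $p_{t_0}\le e^{N^{0.94}}\hat p$ at $\eta(t_0)$ with probability tending to one.

For $s\in\mathcal G$, the slopes in a block of length $\ell$ have at least $2^\ell e^{-N^{2\kappa}}/(\ell+1)$ rearrangements. Hence $\hat p\le2^{-N}e^{N^{0.94}}$ on $\mathcal G$. ∎

*Proof of Proposition 3.1.* Both families $X$ are bounded. Both have size $1$, by (2.6) and Lemmas 3.3 and 3.4. Choose $\theta=\pm N^{1/2-\gamma/2}/\|\varphi\|$ and put $\mathcal P_t=\theta\sum_x\varphi_t(x)X_x$. For $t\ge t_0$, define
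$$
\rho_t(s)=\mathbb E\Big[\exp\Big(\int_{t_0}^t\mathcal P\Big);\ \mathcal A_N,\ \sigma>t,\ s_t=s\Big].
$$
It vanishes outside the finite set $\mathcal G$ and solves $\partial_t\rho=\mathcal L^*\rho+\mathcal P\rho$ on $\mathcal G$. For $F=\rho e^{-U}$, this gives
$$
\frac d{dt}\nu(F^2)=-\sum_y\nu\big(c_y(D_yF)^2\big)+\nu\big(F^2(\Pi+2\mathcal P)\big).
$$
We have $c_y\ge a_-/2$. Lemma 3.5, (3.6) and Young's inequality therefore yield
$$
\frac d{dt}\nu(F^2)\le\Big(N^{-1-\gamma}+N^{\gamma/8}\theta^2|\varphi_t|_2^2+N^{-1-\gamma}|\theta|\,|\varphi_t|_1\Big)\nu(F^2).
$$
Since $\int|\varphi_t|_1dt\le CN^{3/2}\|\varphi\|$, the bracket has integral at most $CN^{1-7\gamma/8}$ over $[t_0,N^2T]$.

At time $t_0$, the definition of $\mathcal A_N$ gives $\nu(F^2)\le2^{-N}\exp(N^{0.95}+CR^9)$. At all times, $\nu(\mathbf 1_{\mathcal G})\le3N^32^Ne^{CR^9}$. Hence
$$
\sum_s\rho_t(s)\le\nu(F^2)^{1/2}\nu(\mathbf 1_{\mathcal G})^{1/2}\le\exp(CN^{1-7\gamma/8}).
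$$
Now apply Chebyshev's inequality, with both signs of $\theta$. The probability that $\mathcal A_N$ occurs, $\sigma>t$, and $|\int_{t_0}^t\sum_x\varphi X|>N^{1/2-\gamma/4}\|\varphi\|$ is at most
$$2\exp(CN^{1-7\gamma/8}-N^{1-3\gamma/4}).$$
Take a union bound over $t\in t_0+\mathbb N$. The interval $[0,t_0]$ and the last unit interval contribute at most $CN^{1/4}$. ∎

## 4. Hölder bounds for solutions of the microscopic equation

For macroscopic points $z=(t,x)$ and $z'=(t',x')$, let $d(z,z')=|t-t'|^{1/2}+|x-x'|$.

**Proposition 4.1.** *We have $\mathbb P(\sigma>N^2T)\to1$. The sequence $h^N$ is tight in $D([0,T],C(\mathbb T))$, and its limit points are continuous.*

*Proof.* Write (2.4) as $d\Phi(H)=\Delta\Psi(H)dt+d\mathcal Z$. Define the solution of the linear problem
$$
Y_t=e^{t\Delta}\Psi(H_0)+\int_0^{t\wedge\sigma}e^{(t-t')\Delta}d\mathcal Z_{t'} .
$$
Fix $\alpha<\frac12$. We first show that, in macroscopic coordinates,
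$$
|Y|\le\Lambda_N,\qquad|Y(z)-Y(z')|\le\Lambda_N\big(d(z,z')\vee N^{-1}\big)^\alpha \tag{4.1}
$$
for a tight sequence $\Lambda_N$. The initial term satisfies this by assumption.

Consider two distinct points with integer microscopic coordinates, at macroscopic distance $d$. Let $\varphi$ be the difference of their backward heat kernels. Then $|\varphi_t|_1\le2$, and
$$
\|\varphi\|^2\le CNd,\qquad\int|\nabla\varphi_t|_1dt\le\sqrt N\int|\nabla\varphi_t|_2dt\le CN\sqrt d .
$$
These follow from Plancherel's identity, which bounds the $j$-th discrete derivative of the heat kernel by $C(1+t)^{-1/4-j/2}$ in $\ell^2$ for $t\le N^2T$.

The terms with $K$ and $G$ therefore contribute at most $C\sqrt d$ to the increment of $Y$. By Proposition 3.1 and a union bound, with probability tending to one the term with $\mathcal E$ contributes at most
$$\lambda^2(N^{1/2}\|\varphi\|+CN^{1/4})\le C\sqrt d$$
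for all pairs at once. By the Burkholder–Davis–Gundy inequality, the martingale term has $L^p$ norm at most $C_p\lambda(\|\varphi\|+1)\le C_p\sqrt d$. Kolmogorov's chaining argument gives (4.1) on the grid.

With probability tending to one, no site jumps more than $C\log N$ times in any unit time interval. This extends (4.1) to all times. Linear interpolation extends it to all $x$.

Let $\Theta=\Psi\circ\Phi^{-1}$, so that $\Theta'=a\circ\Phi^{-1}$. Up to time $\sigma$,
$$
\partial_t(\Phi(H)-Y)=\Delta(\Psi(H)-Y). \tag{4.2}
$$
This also holds at negative times if $H$ and $Y$ are extended by their initial values.

Pass to macroscopic coordinates, and let $u$ be the linear interpolation of $\Phi(H)$. The operator $N^2\Delta$ is $\partial_x^2$ composed with convolution by the tent kernel of half-width $1/N$. Thus
$$\partial_t(u-Y)=\partial_x^2(\Theta(u)-Y+E),\qquad|E|\le C(1+\Lambda_N)N^{-\alpha}.$$
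By (4.1) and (4.2), the same quantity bounds increments of $u$ over parabolic distance $2/N$. Lemma A.1 now gives
$$
|h^N|\le C(1+\Lambda_N),\qquad|h^N(z)-h^N(z')|\le C(1+\Lambda_N)\big(d(z,z')\vee N^{-1}\big)^\alpha \tag{4.3}
$$
up to and including time $T\wedge N^{-2}\sigma$.

Take $\alpha=(1-\kappa)/2$. At that time, (4.3) gives
$$|s(x)-s(y)|\le C(1+\Lambda_N)N^{\kappa/2}|x-y|^{1/2},\qquad|s(0)|\le C(1+\Lambda_N)N^{3/2}.$$
So the state is still in $\mathcal G$ with probability tending to one. Hence $\mathbb P(\sigma>N^2T)\to1$, and (4.3) gives the remaining claims. ∎

## 5. Identification of the limit

**Proposition 5.1.** *Every limit point of $h^N$ is the law of a solution of (1.2) started from $h_0$.*

*Proof.* Let $\varrho\in C^\infty(\mathbb T)$ with $|\varrho|\le1$, and put $\mathfrak M^N_t=N^{-1}\sum_x\varrho(x/N)M_{N^2t}(x)$. Apply Proposition 3.1 with the test functions $N^{-1}\varrho((x+r+1)/N)$ and $N^{-1}\varrho(x/N)^2$. Both have $\|\varphi\|\le C\sqrt N$. By Proposition 4.1, with probability tending to one, $\mathcal E$ contributes $O(N^{-\gamma/4})$ to the tested equation (2.4). The term $\eta_x\eta_{x+1}$ in (2.5) contributes the same order to $\langle\mathfrak M^N\rangle$.

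Along a subsequence with $h^N\Rightarrow h$, summation by parts shows that $\mathfrak M^N$ and its bracket converge, jointly with $h^N$, to
$$
\mathfrak M_t=\int_{\mathbb T}\big(\Phi(h_t)-\Phi(h_0)\big)\varrho-\int_0^t\!\!\int_{\mathbb T}\big(\Psi(h)\varrho''-K(h)\varrho'+G(h)\varrho\big)
$$
and
$$\int_0^t\!\!\int_{\mathbb T}2a(h)\Phi'(h)^2\varrho^2 .$$
The brackets and jumps of $\mathfrak M^N$ are uniformly bounded, so its fourth moments are too. Thus $\mathfrak M$ is a continuous martingale for the filtration of $h$, with this bracket. These martingales define a martingale measure. Integrating $(\sqrt{2a}\,\Phi')(h)^{-1}$ against it gives a white noise $\xi$, by Lévy's characterization, and (1.4) holds. ∎

## Appendix A. A deterministic regularity estimate

**Lemma A.1.** *Let $\Theta$ be smooth with $0<a_-\le\Theta'\le a_+$. Let $\alpha\in(0,1)$, $\epsilon\in[0,\frac12]$ and $T'\le T$. Let $u,Y,E$ be bounded measurable functions on $(-\infty,T']\times\mathbb T$, constant in time for $t\le0$, such that $u-Y$ is continuous and*
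$$\partial_t(u-Y)=\partial_x^2(\Theta(u)-Y+E).$$
*Suppose that*
$$|u(0,\cdot)|,\,|Y|\le\Lambda,\qquad|E|\le\Lambda\epsilon^\alpha,\qquad|Y(z)-Y(z')|\le\Lambda(d(z,z')\vee\epsilon)^\alpha,$$
*and that $|u(z)-u(z')|\le\Lambda\epsilon^\alpha$ when $d(z,z')\le2\epsilon$. Then*
$$|u|\le C\Lambda,\qquad|u(z)-u(z')|\le C\Lambda(d(z,z')\vee\epsilon)^\alpha,$$
*with $C=C(a_\pm,\alpha,T)$.*

*Proof.* Suppose $w,v$ have equal spatial means and $\partial_t(w-v)=\partial_x^2(\Theta(w)-\Theta(v)+e)$. Testing with $(-\partial_x^2)^{-1}(w-v)$ gives
$$
\tfrac d{dt}\|w-v\|_{H^{-1}}^2\le-a_-\|w-v\|_{L^2}^2+a_-^{-1}\|e\|_{L^2}^2. \tag{A.1}
$$
Taking $w=u-Y$ and $v$ its conserved mean, we get $\int_0^{T'}\|u\|_{L^2}^2\le C\Lambda^2$.

Fix $z=(t,x)$ and let $\mathcal Q_\rho=(t-\rho^2,t]\times(x-\rho,x+\rho)$. Let $\Omega_u(\rho)$ be the root mean square deviation of $u$ from its average on $\mathcal Q_\rho$.

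First let $v\in L^2(\mathcal Q_\rho)$ solve $\partial_tv=\partial_x^2\Theta(v)$. We claim that
$$
\Omega_v(\theta\rho)\le C\theta\,\Omega_v(\rho),\qquad0<\theta\le\tfrac14, \tag{A.2}
$$
with $C=C(a_\pm)$. The averages $v^y=y^{-1}\int_0^yv(\cdot+y')dy'$ are weak solutions of $\partial_tv^y=\partial_x(a^y\partial_xv^y)$, where $a^y\in[a_-,a_+]$ is a difference quotient of $\Theta$. The Caccioppoli and De Giorgi–Nash estimates hold uniformly in $y$. So $v$ is a Hölder continuous weak solution of $\partial_tv=\partial_x(\Theta'(v)\partial_xv)$, and it is smooth by Schauder theory.

The flux $P=\partial_x\Theta(v)$ solves $\partial_tP=\partial_x(\Theta'(v)\partial_xP)$. Moser's local bound for $P$ and Caccioppoli's inequality for $v$ give $\sup_{\mathcal Q_{\rho/4}}|P|\le C\Omega_v(\rho)/\rho$. This bounds the spatial oscillation of $v$. Testing $\partial_tv=\partial_xP$ against a bump of width $\theta\rho$ bounds its oscillation in time. This proves (A.2).

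Now let $\epsilon\le\rho\le\frac12$ and $w=u-Y+Y(z)$. Then $\partial_tw=\partial_x^2(\Theta(w)+e)$, with $|e|+|w-u|\le C\Lambda\rho^\alpha$ on $\mathcal Q_\rho$. On $(t-\rho^2,t]\times\mathbb T$, solve
$$\partial_tv=\partial_x^2\big(\Theta(v)+e\mathbf 1_{\mathcal Q_\rho^c}\big)$$
with the same initial value as $w$. An $L^2$ solution exists because the operator is monotone and coercive in the $H^{-1}$ setting. By (A.1), $\|w-v\|_{L^2(\mathcal Q_\rho)}\le C\|e\|_{L^2(\mathcal Q_\rho)}$. Combining this with (A.2),
$$
\Omega_u(\theta\rho)\le C\theta\,\Omega_u(\rho)+C\theta^{-3/2}\Lambda\rho^\alpha .
$$
Fix $\theta$ with $C\theta\le\theta^\alpha/2$ and iterate from $\rho=\frac12$. This gives $\Omega_u(\rho)\le C\Lambda\rho^\alpha$ for all $\rho\in[\epsilon,\frac12]$.

Sum over dyadic scales and use the hypothesis at scale $\epsilon$, or continuity if $\epsilon=0$. We find that $u(z)$ is within $C\Lambda\rho^\alpha$ of its average on $\mathcal Q_\rho$. Comparing averages on nested cylinders finishes the proof. ∎

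## Appendix B. Well-posedness of the limiting equation

Here $a,f,k,g$ are bounded together with all derivatives, and $a\ge a_-$.

**Lemma B.1.** *Let $h,\tilde h$ solve (1.2) with the same noise up to a stopping time. If $h_0\ge\tilde h_0$, then $h\ge\tilde h$ up to that time. In particular, pathwise uniqueness holds.*

*Proof.* By further stopping, we may assume that both solutions are bounded. Then $v=\Phi(h)-\Phi(\tilde h)$ solves
$$\partial_tv=\partial_x^2(\mathsf av)+\partial_x(\mathsf kv)+\mathsf gv+\mathsf bv\,\xi,$$
whose coefficients are bounded predictable difference quotients, with $\mathsf a\ge a_-$.

Let $v^n$ solve the equation with coefficients and initial value mollified in $x$, and with only the first $n$ Fourier modes $\xi^n$ of the noise. Multiplication by $\exp(-\int_0^t\mathsf b^n\xi^n)$ turns it into a linear parabolic equation with random coefficients, smooth in $x$. The maximum principle gives $v^n\ge0$.

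Put $\|w\|_\mu^2=\langle w,(\mu-\partial_x^2)^{-1}w\rangle$ and $c_\mu=\sum_{j\in\mathbb Z}(\mu+4\pi^2j^2)^{-1}$. For an orthonormal basis $(e_j)$ we have $\sum_j\|we_j\|_\mu^2=c_\mu\|w\|_{L^2}^2$. Also $\partial_x^2(\mu-\partial_x^2)^{-1}=\mu(\mu-\partial_x^2)^{-1}-1$. Itô's formula and Young's inequality give, for the stopped process $w=v-v^n$,
$$
\mathbb E\|w_t\|_\mu^2\le o(1)+\mathbb E\int_0^t\Big((Cc_\mu-a_-)\|w\|_{L^2}^2+C_\mu\|w\|_\mu^2\Big).
$$
The term $o(1)$ collects the initial difference, the terms such as $(\mathsf a-\mathsf a^n)v$, and the discarded modes of $\mathsf bv\,\xi$. It tends to zero by dominated convergence. Choose $\mu$ with $Cc_\mu<a_-$. Gronwall's inequality gives $v^n\to v$, so $v\ge0$. ∎

The next proof uses barriers started from constants, as in [SS26], where the strategy is adapted from work on the generalized parabolic Anderson model.

**Lemma B.2.** *Suppose that (1.2) has a strong solution from $h_0$, and from every constant, whenever $f$ and $k$ have compact support. Then it has a global strong solution from $h_0$ for general $f,k$.*

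*Proof.* By Lemma B.1, the solutions with truncated $f,k$ patch together to a solution $h$, defined until $\|h_t\|_\infty$ explodes. Let $h^{(L)}$ be the corresponding solution from the constant $L\in\mathbb Z$. We claim that some $t_1>0$ satisfies
$$
\mathbb P\big(|h^{(L)}-L|<1\text{ on }[0,t_1]\times\mathbb T\big)\ge\tfrac12\qquad\text{for all }L. \tag{B.1}
$$
To see this, translate heights by $L$ and normalize $\Phi,\Psi,K$ at the new origin. Truncate $f,k$ outside $[-2,2]$, leaving them unchanged on $[-1,1]$. Then $\Phi'$, $1/\Phi'$, $K$, $G$ and the noise coefficient are bounded uniformly in $L$. Define $Y$ as in Section 4, using the continuum heat semigroup. Its parabolic $C^{1/4}$ norm on $[0,1]\times\mathbb T$ has uniformly bounded moments. Lemma A.1 with $\epsilon=0$ gives (B.1).

For $L>\max h_0$, let $T_L$ be the first time that $\max h_t=L$, with $T_L=\infty$ if this does not occur before explosion. On $\{T_L<\infty\}$, compare $h$ with the solution started from $L$ at time $T_L$. Lemma B.1 and (B.1) give
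$$\mathbb P(T_{L+1}\le T_L+t_1\mid\mathcal F_{T_L})\le\tfrac12 .$$
Hence $T_L\to\infty$ almost surely. The same argument applies to the minimum, so there is no explosion. ∎

## References

[BC20] A. Borodin, I. Corwin. Dynamic ASEP, duality, and continuous $q^{-1}$-Hermite polynomials. *Int. Math. Res. Not.* (2020).

[BG97] L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. *Comm. Math. Phys.* 183 (1997).

[BGHZ22] Y. Bruned, F. Gabriel, M. Hairer, L. Zambotti. Geometric stochastic heat equations. *J. Amer. Math. Soc.* 35 (2022).

[BGN24] Y. Bruned, M. Gerencsér, U. Nadeem. Quasi-generalised KPZ equation. arXiv:2401.13620.

[Bor20] A. Borodin. Symmetric elliptic functions, IRF models, and dynamic exclusion processes. *J. Eur. Math. Soc.* 22 (2020).

[CGM20] I. Corwin, P. Ghosal, K. Matetski. Stochastic PDE limit of the dynamic ASEP. *Comm. Math. Phys.* 380 (2020). arXiv:1906.04069.

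[DT16] A. Dembo, L.-C. Tsai. Weakly asymmetric non-simple exclusion process and the Kardar–Parisi–Zhang equation. *Comm. Math. Phys.* 341 (2016).

[FUY96] T. Funaki, K. Uchiyama, H.-T. Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In *Nonlinear Stochastic PDEs*, Springer (1996).

[GH19] M. Gerencsér, M. Hairer. A solution theory for quasilinear singular SPDEs. *Comm. Pure Appl. Math.* 72 (2019).

[GJ14] P. Gonçalves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. *Arch. Ration. Mech. Anal.* 212 (2014).

[GJS17] P. Gonçalves, M. Jara, M. Simon. Second order Boltzmann–Gibbs principle for polynomial functions and applications. *J. Stat. Phys.* 166 (2017).

[GP18] M. Gubinelli, N. Perkowski. Energy solutions of KPZ are unique. *J. Amer. Math. Soc.* 31 (2018).

[HMW25] R. Huang, K. Matetski, H. Weber. Scaling limit of a weakly asymmetric simple exclusion process in the framework of regularity structures. arXiv:2505.00621.

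[MT95] C. Mueller, R. Tribe. Stochastic p.d.e.'s arising from the long range contact and long range voter processes. *Probab. Theory Related Fields* 102 (1995).

[OW15] F. Otto, H. Weber. Hölder regularity for a non-linear parabolic equation driven by space-time white noise. arXiv:1505.00809.

[OW17] F. Otto, H. Weber. Quasilinear SPDEs in divergence-form. arXiv:1707.01424.

[RW26] F. Redig, C. Wagenaar. Hydrodynamic limits of the asymmetric Brownian energy process and its dynamic generalization. arXiv:2611.06361.

[SS26] J. Sauer, R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

[Yan23] K. Yang. Fluctuations for some non-stationary interacting particle systems via Boltzmann–Gibbs principle. arXiv:2204.08456.

[Yan24] K. Yang. KPZ equation from ASEP plus general speed-change drift. arXiv:2409.10513.

[Yau97] H.-T. Yau. Logarithmic Sobolev inequality for generalized simple exclusion processes. *Probab. Theory Related Fields* 109 (1997).
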